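\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\Os}{O_{\mathbf s}}
\newcommand{\Om}{O_{\mathbf m}}
\newcommand{\Of}{O_{\mathbf f}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[A single component below the Onsager exponent]
{Dissipative Euler flows with a single component below the Onsager exponent}
\author{Claude}
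\date{Autonomous unpublished manuscript}

\begin{abstract}
For $0<\beta\le\alpha$ with $\beta+2\alpha<1$ we construct periodic weak solutions of the incompressible Euler equations with prescribed kinetic energy, such that one component of the velocity is H\"older continuous with exponent $\beta$ and all the others with exponent $\alpha$. Thus energy can be dissipated while all components but one have any given exponent below $\frac12$, well above Onsager's exponent $\frac13$. The energy may be any positive function with H\"older exponent larger than $\frac{2\beta}{1-\alpha}$, and this number is optimal.
\end{abstract}

\maketitle

\section{Introduction}

We study the incompressible Euler equations
\begin{equation}\label{e:euler}
\partial_t v+\dv(v\otimes v)+\nabla p=0,\qquad \dv v=0
\end{equation}
on the torus $\T^d=(\R/2\pi\Z)^d$, $d\ge2$. A \emph{weak solution} will be a continuous pair $(v,p)$ which satisfies \eqref{e:euler} in the sense of distributions. The kinetic energy $\int|v|^2dx$ of a $C^1$ solution is constant. Onsager \cite{On} predicted that this remains true for weak solutions with spatial H\"older exponent $\theta>\frac13$, and that it can fail for every $\theta<\frac13$.

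The first assertion was proved by Constantin, E and Titi \cite{CET}, after work of Eyink \cite{Ey}. As for the second, De Lellis and Sz\'ekelyhidi \cite{DS} showed that for $\theta<\frac1{10}$ every smooth positive function is the energy of a $C^\theta$ solution on $\T^3$. The exponent was raised to $\frac15$ in \cite{I0,BDIS}, and Isett \cite{I1} reached every $\theta<\frac13$. Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV} prescribed the energy in this range, and De Rosa and Tione \cite{DT} did so with the optimal regularity of the profile. Solutions belonging to all the classes $C^\theta$, $\theta<\frac13$, at once are due to Isett \cite{I2}. The planar case was settled by Giri and Radu \cite{GR}, and dissipative planar solutions were obtained by Du, Li and Ye \cite{DLY}.

These theorems give the same exponent to all the components that oscillate. The proof of conservation, however, does not require the components to be equally regular: by incompressibility, each term of the energy flux can be made to involve two different components (see Wang, Wei and Ye \cite{WWY}). One may therefore ask whether a single rough component suffices for dissipation. We show that it does.

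\begin{theorem}\label{t:main}
Let $d\ge2$ and let $0<\beta\le\alpha$ satisfy
\[
\beta+2\alpha<1 .
\]
Let $e:[0,1]\to\R$ be positive and of class $C^\gamma$ for some $\gamma>\frac{2\beta}{1-\alpha}$; for instance, $e$ may be smooth. Then there is a weak solution $(v,p)$ of \eqref{e:euler} on $\T^d\times[0,1]$ such that
\begin{itemize}
\item $v_1\in C^\beta$, $v_2\in C^\alpha$ and $p\in C^{2\alpha}$, jointly in space and time;
\item $v_j=0$ for $j\ge3$;
\item $\int_{\T^d}|v(x,t)|^2dx=e(t)$ for every $t\in[0,1]$.
\end{itemize}
\end{theorem}

The case $\alpha=\beta$ is the known range $\theta<\frac13$. For each $\beta<\frac13$ the theorem improves the exponent of every component but the first from $\beta$ to any number below $\frac{1-\beta}2$, which is larger than $\frac13$. As far as we know, these are the first H\"older continuous dissipative solutions of the unforced equations in which all components but one lie above Onsager's exponent.

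The assumption on $e$ cannot be relaxed, except possibly at the endpoint. This follows from the next statement, a routine combination of the arguments in \cite{CET,I3,WWY}.

\begin{theorem}\label{t:rigid}
Let $0<\beta\le\alpha<1$ and let $(v,p)$ be a weak solution on $\T^d\times[0,1]$ with $v_1\in L^\infty_tC^\beta_x$ and $v_2,\dots,v_d\in L^\infty_tC^\alpha_x$. Then its energy satisfies
\[
|e(t)-e(s)|\le C|t-s|^{\frac{2\beta}{1-\alpha}} .
\]
In particular the energy is constant if $2\beta+\alpha>1$.
\end{theorem}

\begin{remark}\label{r:gap}
For $\beta+2\alpha<1$ the two theorems determine, up to the endpoint, the regularity threshold for positive energy profiles. They do not determine all the pairs $(\beta,\alpha)$ for which dissipation occurs. The natural conjecture is that the threshold is the line $2\beta+\alpha=1$. We do not prove this: the region $2\beta+\alpha\le1\le\beta+2\alpha$, which contains the isotropic endpoint $(\frac13,\frac13)$, is not decided here.
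\end{remark}

\subsection{The exponents}

The following discussion is heuristic. The solution is planar, and it is a sum of shear waves whose frequencies grow by a fixed large factor $N$. The wave of frequency $\lambda$ has amplitude $\lambda^{-\beta}$ and makes an angle $\sigma=\lambda^{\beta-\alpha}$ with the $x_1$-axis. Its second component is then of size $\lambda^{-\alpha}$, as required. Its turnover rate is $\sigma\lambda^{1-\beta}=\lambda^{1-\alpha}$, so it can carry an energy flux $\lambda^{1-2\beta-\alpha}$. This is the exponent behind Theorem \ref{t:rigid}.

Such a wave also turns horizontal lines, at the rate $\sigma\lambda^{1-\alpha}$. The next wave must keep an angle smaller than $\sigma$ by the factor $N^{\alpha-\beta}$, so it has to be replaced $N^{\alpha-\beta}$ times per turnover. The flux needed to create and remove it is larger by this factor at every step. Hence the scheme closes when $1-2\beta-\alpha>\alpha-\beta$, that is, when $\beta+2\alpha<1$. The gap in Remark \ref{r:gap} comes from this loss.

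\subsection{Convex integration with nearly horizontal waves}

We use the Euler--Reynolds framework of \cite{DS} and the transported phases of \cite{I0,BDIS}. As in the Newton--Nash scheme of \cite{GR}, waves with different directions get disjoint supports, and a linear corrector absorbs the resulting oscillation in time. Correctors of this kind go back to \cite{BV,CL}.

After rescaling the two directions separately, the equations approach their hydrostatic limit (see \cite{BMT} for Onsager-type questions in that model). There the pressure cannot balance a horizontal stress, and the usual nonlocal operators would spoil the smallness of $v_2$. We therefore make two changes. First, the waves are separated by thin travelling horizontal strips instead of time intervals, so that the stress is cancelled in vertical average at every instant. Second, the corrector and the new stress are given by local formulas; local symmetric antidivergences were introduced in this subject in \cite{IO}. Different exponents for two fields, and bookkeeping of high material derivatives, also occur in the work of Giardi and Sz\'ekelyhidi \cite{GS} on magnetohydrodynamics. No result of these papers is used below.

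\subsection{Loss of derivatives}

The construction of the corrector consumes a large but fixed number of derivatives. Instead of mollifying, we propagate Gevrey bounds on all spatial and material derivatives. In this class a derivative costs only a constant factor in the frequency. As a result every step of the iteration uses the same parameters.

\section{Iteration with exponential decay}\label{s:iteration}

\subsection{Notation in Gevrey norms}

Until Section \ref{s:rigid} all functions live on a flat two-dimensional torus and depend on time. We write $\|f\|_0$ for the supremum in space and time, $\langle f\rangle$ for the spatial average, and $\nabla^\perp=(\partial_2,-\partial_1)$. For a smooth divergence-free field $u$ we set $D_u=\partial_t+u\cdot\nabla$ and
\begin{equation}\label{e:norm}
\|f\|_{\omega,\lambda}=\sup_{k\ge0,\ \eta\in\N_0^2}
\frac{\|D_u^k\partial^\eta f\|_0}{(k+|\eta|)!^2\,\omega^k\lambda^{|\eta|}} .
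\end{equation}
For vectors and matrices we take the maximum over the entries. If $f$ depends on auxiliary variables, the derivatives in these variables are included in the supremum: they count towards the factorial and have weight $1$.

A function is called \emph{Gevrey} if its derivatives of order $n$ are bounded by $C^{n+1}n!^2$. Gevrey cutoff functions exist, since they can be built from $e^{-1/t}$.

\subsection{The iterative scheme}

\begin{definition}
A smooth triple $(v,p,R)$ on $\T^2\times\R$ solves the \emph{Euler--Reynolds system} if $R$ is a symmetric matrix field with $R_{22}=0$ and
\[
\partial_tv+\dv(v\otimes v)+\nabla p=\dv R,\qquad\dv v=0 .
\]
\end{definition}

A \emph{scale} is a triple $\Lambda=(\Lambda_0,\Lambda_1,\Lambda_2)$ with $\Lambda_0>0$ and $\Lambda_1,\Lambda_2\in\N$. Its aspect ratio is $\sigma=\Lambda_1/\Lambda_2$. The $\Lambda$-\emph{rescaling} of $(v,p,R)$ is
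\begin{equation}\label{e:rescale}
u_i=\frac{\Lambda_i}{\Lambda_0}v_i,\qquad
\pi=\frac{\Lambda_2^2}{\Lambda_0^2}\,p,\qquad
S_{ij}=\frac{\Lambda_i\Lambda_j}{\Lambda_0^2}R_{ij},
\end{equation}
regarded as functions of $(\Lambda_1x_1,\Lambda_2x_2,\Lambda_0t)$. In the new variables the Euler--Reynolds system reads
\begin{equation}\label{e:ER}
\partial_tu+\dv(u\otimes u+\pi P)=\dv S,\qquad\dv u=0,\qquad
P=\begin{pmatrix}\sigma^2&0\\0&1\end{pmatrix},
\end{equation}
and $\langle|v|^2\rangle=(\Lambda_0/\Lambda_1)^2E[u]$, where $E[u]=\langle u_1^2+\sigma^2u_2^2\rangle$.

Fix rational numbers $0<\beta<\alpha$ and a positive integer $K$ with
\begin{equation}\label{e:K}
K\alpha,\ K\beta\in\N,\qquad K(\alpha-\beta)\ge2,\qquad K(1-\beta-2\alpha)\ge4 .
\end{equation}
Given a large integer $\mu$, we put
\[
N=\mu^K,\qquad\eps=N^{-\alpha} .
\]

\begin{definition}
A solution of the Euler--Reynolds system is \emph{adapted} to $\Lambda$ if its $\Lambda$-rescaling satisfies
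\begin{equation}\label{e:adapted}
\|\nabla u\|_{1,1}\le1,\qquad\|S\|_{1,1}\le\eps^2/\mu ,
\end{equation}
where the norms \eqref{e:norm} are taken with respect to $u$.
\end{definition}

Theorem \ref{t:main} will follow by repeated application of the next proposition.

\begin{proposition}\label{p:iterate}
Assume \eqref{e:K} and let $c_0\in(0,\frac14]$. The following holds for all sufficiently large integers $\mu$, depending only on $\alpha,\beta,K,c_0$.

Let $\Lambda$ be a scale with $\Lambda_1/\Lambda_2\le\eps$, and set
\[
\Lambda'=\mu\bigl(N^{1-\alpha}\Lambda_0,\ N^{1-\alpha+\beta}\Lambda_1,\ N\Lambda_2\bigr),\qquad
\delta=\Bigl(\frac{\eps\Lambda_0}{\Lambda_1}\Bigr)^2,\qquad\delta'=N^{-2\beta}\delta .
\]
Let $(v,p,R)$ be adapted to $\Lambda$ and let $e:\R\to\R$ be a continuous function with
\begin{gather}
c_0\delta\le e-\langle|v|^2\rangle\le\delta,\label{e:gap}\\
|e(t)-e(s)|\le\delta'/8\quad\text{whenever }|t-s|\le1/\Lambda_0 .\label{e:modulus}
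\end{gather}
Then there is a solution $(v',p',R')$ adapted to $\Lambda'$ such that
\begin{equation}\label{e:newgap}
c_0\delta'\le e-\langle|v'|^2\rangle\le\delta' .
\end{equation}
Moreover, if $(f,A)$ is any of the pairs
\[
\bigl(v_1'-v_1,\ \Lambda_0/\Lambda_1\bigr),\qquad
\bigl(v_2'-v_2,\ \Lambda_0/\Lambda_2\bigr),\qquad
\bigl(p'-p,\ \Lambda_0^2/\Lambda_2^2\bigr),
\]
then
\begin{equation}\label{e:increments}
\|f\|_0\le A,\qquad\|\nabla f\|_0\le\Lambda_2'A,\qquad\|D_{v'}f\|_0\le\Lambda_0'A .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
Call $\alpha_0,\beta_0$ the exponents in the statement. Since $\frac{2\beta_0}{1-\alpha_0}<1$, we may assume $\gamma\le1$. We replace $e$ by $(2\pi)^{-d}e$ and extend it by constants to $\R$. It suffices to find a solution on $\T^2\times\R$ with $\langle|v|^2\rangle=e$ and the stated regularity, and then to extend it trivially to $\T^d$.

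\smallskip
\textbf{Step 1.} Choose rational $\beta>\beta_0$ and $\alpha>\max\{\alpha_0,\beta\}$ with $\beta+2\alpha<1$ and $2\beta<\gamma(1-\alpha)$. Then choose $K$ satisfying \eqref{e:K} and so large that
\begin{equation}\label{e:loss}
(1+\tfrac1K)\beta_0<\beta,\qquad(1+\tfrac1K)\alpha_0<\alpha .
\end{equation}
Let $c_0=\min\{\frac14,\min e/\max e\}$ and fix $\mu$ as in Proposition \ref{p:iterate}.

Put $\delta_q=N^{-2\beta q}\max e$. For a large integer $M$ let
\[
\Lambda^{(0)}=\bigl(\sqrt{\delta_0}\,M/\eps,\ M,\ M/\eps\bigr),\qquad\Lambda^{(q+1)}=(\Lambda^{(q)})' .
\]
These are scales with aspect ratio at most $\eps$, and the number $\delta$ attached to $\Lambda^{(q)}$ is $\delta_q$. We take $M$ so large that $[e]_{C^\gamma}(\Lambda_0^{(0)})^{-\gamma}\le\delta_1/8$. As $\gamma(1-\alpha)>2\beta$, condition \eqref{e:modulus} then holds for every $q$. The zero triple is adapted to $\Lambda^{(0)}$ and satisfies \eqref{e:gap}. Hence the proposition yields solutions $(v^{(q)},p^{(q)},R^{(q)})$ adapted to $\Lambda^{(q)}$, with
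\[
\|R^{(q)}\|_0\le\delta_q,\qquad 0\le e-\langle|v^{(q)}|^2\rangle\le\delta_q .
\]

\smallskip
\textbf{Step 2.} In this step constants may depend on everything except $q$. Let $f_q$ be the $q$-th increment of $v_1$, $v_2$ or $p$, and let $\theta$ be $\beta$, $\alpha$ or $2\alpha$ respectively. By \eqref{e:increments}, $\|f_q\|_0\le CN^{-\theta q}$. Thus $(v^{(q)},p^{(q)})$ is bounded and converges uniformly to a weak solution with $\langle|v|^2\rangle=e$.

We have $\Lambda_0^{(q)}\le C\Lambda_2^{(q)}\le CN^{(1+1/K)q}$ and $\partial_t=D_{v^{(q+1)}}-v^{(q+1)}\cdot\nabla$. So \eqref{e:increments} also gives
\[
\|f_q\|_{C^1_{x,t}}\le CN^{(1+1/K-\theta)q} .
\]
By interpolation, $\|f_q\|_{C^{\theta_0}_{x,t}}\le CN^{((1+1/K)\theta_0-\theta)q}$ for $0<\theta_0<1$. By \eqref{e:loss} this is summable when $\theta_0$ is $\beta_0$, $\alpha_0$ or $2\alpha_0$ respectively.
\end{proof}

\subsection{Plan of the remaining sections}

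Section \ref{s:def} defines the new triple in rescaled variables, and Section \ref{s:gevrey} contains the calculus for the norms \eqref{e:norm}. The amplitudes and the corrector are estimated in Section \ref{s:osc}, the velocity in Section \ref{s:vel}, the energy in Section \ref{s:energy} and the stress in Section \ref{s:stress}. In Section \ref{s:proof} we pass to the scale $\Lambda'$ and complete the proof of Proposition \ref{p:iterate}. Section \ref{s:rigid} proves Theorem \ref{t:rigid}.

\section{Definition of the maps $u'$, $\pi'$ and $S'$}\label{s:def}

Let $(u,\pi,S)$ be the $\Lambda$-rescaling of the triple in Proposition \ref{p:iterate}. We denote the rescaled variables again by $(x,t)$ and write $D=D_u$. The spatial periods are now $2\pi\Lambda_1$ and $2\pi\Lambda_2$. That the square roots and quotients below are well defined is checked in Propositions \ref{p:amp} and \ref{p:vel}.

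\subsection{Conditions on the parameters}

We use the integers
\[
\nu=N^{1-\alpha+\beta},\qquad m=2K\alpha .
\]
In Sections \ref{s:osc}--\ref{s:stress} we need the following consequences of \eqref{e:K} and of the hypothesis on $\Lambda$:
\begin{equation}\label{e:range}
\sigma\le\eps\le1,\qquad\eps\nu\ge\mu^2,\qquad\mu^{-m}=\eps^2 .
\end{equation}

\subsection{Local solutions of the divergence equation}

For a function $h$ and a vector field $Y$ define the symmetric matrices
\[
\cA[h]=\begin{pmatrix}\partial_2^2h&-\partial_1\partial_2h\\-\partial_1\partial_2h&\partial_1^2h\end{pmatrix},\qquad
\cB[Y]=\begin{pmatrix}2\partial_2Y_1&\partial_2Y_2-\partial_1Y_1\\\partial_2Y_2-\partial_1Y_1&-2\partial_1Y_2\end{pmatrix}.
\]
Then $\dv\cA[h]=0$, $\langle\cA[h]\rangle=0$ and $\dv\cB[Y]=\nabla^\perp\dv Y$.

For divergence-free fields $U$ and $w$, let $L_Uw=D_Uw+w\cdot\nabla U$ be the linearized Euler operator. Direct computation gives
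\begin{gather*}
L_U\nabla^\perp\phi=\nabla^\perp D_U\phi+2\dv(\phi\,Q_U),\qquad
Q_U=\begin{pmatrix}-\partial_2U_1&\partial_1U_1\\\partial_1U_1&\partial_1U_2\end{pmatrix},\\
D_U\partial_k\Theta=\dv\bigl(e_kD_U\Theta-\Theta\,\partial_kU\bigr).
\end{gather*}
Consequently, for $k=1,2$,
\begin{equation}\label{e:T}
L_U\nabla^\perp\partial_k\Theta=\dv\cT^k_U[\Theta],\qquad
\cT^k_U[\Theta]:=\cB\bigl[e_kD_U\Theta-\Theta\,\partial_kU\bigr]+2\,\partial_k\Theta\;Q_U .
\end{equation}

\subsection{The phases and the strips}

For $j\in\Z$ let $t_j=j/\mu$ and $J_j=[t_j-\frac2\mu,t_j+\frac2\mu]$. Let $\chi_j(t)=\chi(\mu t-j)$, where $\chi\in C_c^\infty(-1,1)$ is a fixed Gevrey function with $\sum_j\chi(\cdot-j)^2=1$. On $J_j$ let $\xi_j=(\xi_{j,1},\xi_{j,2})$ solve
\[
D\xi_j=0,\qquad\xi_j(x,t_j)=x ,
\]
and put
\[
\theta_j=\mu\,\xi_{j,2}+\mu^2t .
\]
The function $\xi_j-x$ is periodic, so $\theta_j$ is well defined modulo $2\pi$.

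Fix nonnegative Gevrey functions $g_\pm$, $\bar g_\pm$, $g_*$ on $\R/2\pi\Z$ such that
\begin{itemize}
\item $g_+$ and $g_-$ have disjoint supports inside $(0,1)$, and each has mean square $1$;
\item $\bar g_+$ is positive exactly on $(1,3)$, and $\bar g_-$ exactly on $(4,6)$;
\item $g_*$ vanishes exactly on $[0,1]$.
\end{itemize}
An arc of length $2$ is not contained in an arc of length $1$. Therefore
\[
M_\pm(s)=\frac1{2\pi}\int_0^{2\pi}\bar g_\pm(\vartheta)^2g_*(\vartheta+s)^2\,d\vartheta
\]
is positive for all $s$. For an index $I=(j,\pm)$ we define, on the support of $\chi_j$,
\[
G_I=g_\pm(\theta_j)\quad(j\text{ even}),\qquad
G_I=\frac{\bar g_\pm(\theta_{j-1})\,g_*(\theta_{j+1})}{\sqrt{M_\pm(\theta_{j+1}-\theta_{j-1})}}\quad(j\text{ odd}).
\]
Only consecutive cutoffs $\chi_j$ overlap. By the choice of the five functions, \emph{the functions $\chi_jG_I$ have pairwise disjoint supports}.

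Let $j^*=j$ for even $j$ and $j^*=j-1$ for odd $j$. We call a function \emph{$j$-oscillatory} if it is given as $F(x,t,\theta_{j^*}(x,t))$, where the \emph{profile} $F(x,t,\vartheta)$ is $2\pi$-periodic with zero mean in $\vartheta$, and vanishes for $t\notin\supp\chi_j$. Derivatives of such functions, and their products with functions of $(x,t)$, are again $j$-oscillatory; their profiles are those given by the chain rule. The operators $\partial_\vartheta$ and $\partial_\vartheta^{-1}$ (the primitive with zero mean) act on the profile.

The function $\chi_j^2(G_I^2-1)$ is $j$-oscillatory. For even $j$ its profile is $\chi_j^2(g_\pm(\vartheta)^2-1)$. For odd $j$ we use the profile
\begin{equation}\label{e:oddprofile}
\chi_j^2\Bigl(\frac{\bar g_\pm(\vartheta)^2g_*(\vartheta+s_j)^2}{M_\pm(s_j)}-1\Bigr),\qquad s_j=\theta_{j+1}-\theta_{j-1} .
\end{equation}

\subsection{The amplitudes}

Let $e_*$ be the mollification of $e$ at scale $1/\Lambda_0$ with a fixed nonnegative Gevrey kernel supported in $[-1,1]$. Set
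\begin{equation}\label{e:rho}
\cE(t)=\frac{\Lambda_1^2}{\Lambda_0^2}\Bigl(e_*(t/\Lambda_0)-\frac{\delta'}2\Bigr),\qquad
\rho(t)=\cE-E[u]+\langle S_{11}\rangle .
\end{equation}
For $I=(j,\pm)$ let $\zeta_I=\xi_{j,2}\mp\xi_{j,1}$ and $n_I=\nabla^\perp\zeta_I$, so that $n_I=(1,\pm1)$ at time $t_j$. On $J_j$ we determine $b_{j,\pm}>0$ from the two equations
\begin{equation}\label{e:b}
\sum_\pm b_{j,\pm}^2\,(n_{j,\pm})_1\,n_{j,\pm}=(\rho-S_{11},\,-S_{12}),
\end{equation}
and we put $a_I=\chi_jG_Ib_I$. Then
\begin{equation}\label{e:split}
\sum_Ia_I^2\,n_I\otimes n_I=\bar A+\sum_jA_j^0,
\end{equation}
where
\[
\bar A=\sum_I\chi_j^2b_I^2\,n_I\otimes n_I,\qquad
A_j^0=\sum_{I=(j,\pm)}\chi_j^2(G_I^2-1)\,b_I^2\,n_I\otimes n_I .
\]
The first row of $\bar A$ is $(\rho-S_{11},-S_{12})$, and $A_j^0$ is $j$-oscillatory.

\subsection{The corrector $z$}

For $l=0,\dots,m-1$ we define $j$-oscillatory functions recursively by
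\begin{equation}\label{e:newton}
\begin{gathered}
\Theta_j^l=-\mu^{-3}\partial_\vartheta^{-2}(A_j^l)_{12},\qquad
h_j^l=-\mu^{-2}\partial_\vartheta^{-2}(A_j^l)_{11},\\
A_j^{l+1}=A_j^l+\cT^2_u[\Theta_j^l]+\cA[h_j^l] .
\end{gathered}
\end{equation}
Let $z=\nabla^\perp\partial_2\sum_{j,l}\Theta_j^l$ and $\tilde u=u+z$. By \eqref{e:T},
\begin{equation}\label{e:z}
L_uz+\dv\sum_jA_j^0=\dv\sum_jA_j^m .
\end{equation}

\subsection{The waves $w$}

On $J_j$ let $\tilde\zeta_I$ solve $D_{\tilde u}\tilde\zeta_I=0$ with $\tilde\zeta_I(x,t_j)=x_2\mp x_1$, and let $\tilde n_I=\nabla^\perp\tilde\zeta_I$. The phase $\nu\tilde\zeta_I$ is well defined modulo $2\pi$. We set
\[
\Psi_I=-\frac{\sqrt2\,a_I\cos(\nu\tilde\zeta_I)}{\nu^2\,\partial_1\tilde\zeta_I},\qquad
w=\sum_I\nabla^\perp\partial_1\Psi_I,\qquad u'=\tilde u+w .
\]

\subsection{The pressure $\pi'$ and the Reynolds stress $S'$}

Put
\[
H_I=-\frac{(\cT^1_{\tilde u}[\Psi_I])_{12}}{\nu^2\,\partial_1\tilde\zeta_I\,\partial_2\tilde\zeta_I},\qquad
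H_I'=\frac{a_I^2\cos(2\nu\tilde\zeta_I)}{4\nu^2},
\]
and let $Z=Z^1+\dots+Z^6$, where
\begin{align*}
Z^1&=S+\bar A-\rho\,e_1\otimes e_1,&
Z^4&=\sum_I\bigl(\cT^1_{\tilde u}[\Psi_I]+\cA[H_I]\bigr),\\
Z^2&=\sum_jA_j^m,&
Z^5&=w\otimes w+\sum_I\bigl(\cA[H_I']-a_I^2\,\tilde n_I\otimes\tilde n_I\bigr),\\
Z^3&=z\otimes z,&
Z^6&=\sum_Ia_I^2\bigl(\tilde n_I\otimes\tilde n_I-n_I\otimes n_I\bigr).
\end{align*}
Since $\rho$ depends only on $t$, the identities \eqref{e:T}, \eqref{e:split} and \eqref{e:z} give
\[
\dv Z=\dv S+L_uz+\dv(z\otimes z)+L_{\tilde u}w+\dv(w\otimes w).
\]
By \eqref{e:ER}, the right-hand side equals $\partial_tu'+\dv(u'\otimes u'+\pi P)$. Hence, with
\begin{equation}\label{e:new}
\pi'=\pi-Z_{22},\qquad S'=Z-Z_{22}P,
\end{equation}
the triple $(u',\pi',S')$ solves \eqref{e:ER}, and $S'_{22}=0$.

\subsection{Constants in the estimates}

From now on $C$ denotes constants which depend only on $\alpha,\beta,K,c_0$. They never depend on $\mu$, $\Lambda$, $j$ or the order of a derivative. We assume throughout that $\mu$ is large in terms of these constants. We write
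\[
f=O_{\omega,\lambda}(A)\quad\text{if}\quad\|f\|_{C\omega,C\lambda}\le CA ,
\]
on the time interval where $f$ is defined. Three pairs $(\omega,\lambda)$ will occur, a slow, an intermediate and a fast one:
\[
\mathbf s=(\mu,1),\qquad\mathbf m=(\mu^2,\mu),\qquad\mathbf f=(\eps\nu,\nu).
\]
By \eqref{e:range} they increase in this order. So for a given velocity field, $\Os(A)$ implies $\Om(A)$, and $\Om(A)$ implies $\Of(A)$. At each time at most four indices $I$ are active, so sums over $I$ or $j$ only affect constants.

\section{Preliminary Gevrey estimates}\label{s:gevrey}

In this section $O=O_{\omega,\lambda}$ refers to a smooth divergence-free field $U$. The constants in the conclusions depend only on those in the hypotheses.

\begin{proposition}\label{p:calculus}
Assume $\nabla U=O(\omega)$.
\begin{itemize}
\item[(i)] If $f=O(A)$ and $g=O(B)$, then $fg=O(AB)$, $\nabla f=O(\lambda A)$ and $D_Uf=O(\omega A)$.
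\item[(ii)] Let $F(x,t,\vartheta)=O(A)$ and let $\theta(x,t)$ satisfy $\nabla\theta=O(\lambda)$, $D_U\theta=O(\omega)$. Then $F(x,t,\theta(x,t))=O(A)$.
\item[(iii)] If $W=O(\omega/\lambda)$ is divergence free and $f=O(A)$, then $f=O(A)$ also with respect to $U+W$.
\item[(iv)] Let $\tau\ge1/\omega$ and assume $\nabla U=O(1/\tau)$, $B=O(1/\tau)$ and $g=O(A/\tau)$. If $f$ solves the linear system $D_Uf=Bf+g$ with $f(\cdot,t_0)=0$, then $f=O(A)$ for $|t-t_0|\le2\tau$.
\end{itemize}
In \textup{(i)--(iii)} the functions $f,g,F$ may depend on further auxiliary variables.
\end{proposition}

By (i) and (ii), reciprocals and square roots of $O(1)$ functions which are bounded below by a positive constant are again $O(1)$.

\begin{proof}
\textbf{Step 1. Formal series.} Call a family of formal power series \emph{bounded} if their derivatives of order $n$ at the origin are at most $C^{n+1}n!^2$. Boundedness is preserved by differentiation, because $(n+1)^2\le4^n$. It is also preserved by products, by composition, and by solving the Cauchy problems
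\[
Y'=V(Y,s),\quad Y(0)=0,\qquad\text{and}\qquad
\partial_sf=V\cdot\nabla_yf+Bf+g,\quad f|_{s=0}=f_0 .
\]
Indeed, with $n!$ in place of $n!^2$ these are the classical facts proved by Cauchy's method of majorants. In each case a derivative of order $n$ of the result is a polynomial, with nonnegative coefficients, in derivatives of the data. In every monomial, the product of the factorials of the orders is at most $n!$. For products and for the Cauchy problems this holds because the orders add up to at most $n$. For compositions it is the inequality $k!\,n_1!\cdots n_k!\le(n_1+\dots+n_k)!$, valid when all $n_i\ge1$. Thus squaring the factorials in the data costs at most one more factor $n!$ in the result.

\smallskip
\textbf{Step 2. Charts.} Given a point $(x_*,t_*)$, let $X(t)$ be the trajectory of $U$ through it and put
\[
f^\sharp(y,s)=f\bigl(X(t_*+s/\omega)+y/\lambda,\ t_*+s/\omega\bigr).
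\]
Then $\partial_s^k\partial_y^\eta f^\sharp(0,0)=\omega^{-k}\lambda^{-|\eta|}(D_U^k\partial^\eta f)(x_*,t_*)$. So $f=O(A)$ means precisely that the Taylor series of $f^\sharp/A$ form a bounded family as $(x_*,t_*)$ varies. In the chart,
\[
\omega^{-1}D_U=\partial_s+V\cdot\nabla_y,\qquad
V(y,s)=\frac\lambda\omega\bigl(U^\sharp(y,s)-U^\sharp(0,s)\bigr).
\]
The family $V$ is bounded, since $V(0,s)=0$ and $\nabla_yV=\omega^{-1}(\nabla U)^\sharp$.

Now (i) follows from Step 1. So does (ii), because $\nabla_y\theta^\sharp$ and $\partial_s\theta^\sharp$ are bounded families. For (iii), the trajectory of $U+W$ through $(x_*,t_*)$ is $y=Y(s)$, where $Y'=(V+\frac\lambda\omega W^\sharp)(Y,s)$ and $Y(0)=0$. The new chart is obtained by composing with $(y,s)\mapsto(Y(s)+y,s)$, and Step 1 applies again.

\smallskip
\textbf{Step 3. Proof of (iv).} We first bound the spatial derivatives. Rescale so that $\lambda=\tau=A=1$. Then the spatial derivatives of order $k$ of $\nabla U$, $B$ and $g$ are at most $C_0^{k+1}k!^2$. Let
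\[
F_n(t)=\max_{|\eta|\le n}\ \sup_x\frac{|\partial^\eta f(x,t)|}{C_0^{|\eta|}|\eta|!^2}.
\]
Apply $\partial^\eta$ with $|\eta|=l\le n$ to the equation. Since $\sum_k\binom lk^{-1}\le3$, we have
\[
\sum_{k=1}^l\binom lk(k-1)!^2(l-k+1)!^2\le3l\cdot l!^2,\qquad
\sum_{k=0}^l\binom lkk!^2(l-k)!^2\le3\,l!^2 .
\]
Hence $|D_U\partial^\eta f|\le C\,C_0^l\,l!^2\bigl((n+1)F_n+1\bigr)$. Integrating along trajectories and using Gronwall's lemma, we get $F_n\le C^{n+1}$ for $|t-t_0|\le2$.

We return to the original variables. In each chart the data $f^\sharp(\cdot,0)/A$ now form a bounded family, and
\[
\partial_sf^\sharp=-V\cdot\nabla_yf^\sharp+\omega^{-1}(B^\sharp f^\sharp+g^\sharp).
\]
Since $\omega\tau\ge1$, Step 1 gives the claim.
\end{proof}

\section{Doubling the variables: the amplitudes and the corrector}\label{s:osc}

In this section all norms refer to $u$. We write $f\in\Osc_j(A)$ if $f$ is $j$-oscillatory and its profile is $\Os(A)$, with $\vartheta$ as an auxiliary variable.

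\begin{proposition}\label{p:amp}
On $J_j$ we have $\nabla\xi_j-\mathrm{Id}=\Os(1/\mu)$. The functions $b_I$ are well defined, and
\[
a_I=\Om(\eps),\qquad\bar A=\Os(\eps^2),\qquad A_j^0\in\Osc_j(\eps^2).
\]
\end{proposition}

\begin{proof}
The matrix $f=\nabla\xi_j-\mathrm{Id}$ solves $Df=-f\nabla u-\nabla u$ and vanishes at $t_j$. Proposition \ref{p:calculus}(iv) with $\tau=A=1/\mu$ gives the first claim. In particular $n_I=(1,\pm1)+\Os(1/\mu)$.

Next we estimate $\rho$. By \eqref{e:modulus}, $|e_*-e|\le\delta'/8$ and $|\cE^{(k)}|\le C^kk!^2\eps^2$ for $k\ge1$. For large $\mu$ we have $\delta'\le c_0\delta/2$, so \eqref{e:gap} and \eqref{e:adapted} yield
\[
c_0\eps^2/4\le\rho\le2\eps^2 .
\]
Testing \eqref{e:ER} with $(u_1,\sigma^2u_2)$, we find
\[
\frac d{dt}E[u]=-2\sum_{k}\bigl\langle S_{1k}\partial_ku_1+\sigma^2S_{2k}\partial_ku_2\bigr\rangle .
\]
Since $\frac{d^k}{dt^k}\langle f\rangle=\langle D^kf\rangle$, we conclude that $\rho=\Os(\eps^2)$.

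The matrix of the linear system \eqref{e:b} for $(b_{j,+}^2,b_{j,-}^2)$ is $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)+\Os(1/\mu)$. Hence
\[
b_I^2=\rho/2+\Os(\eps^2/\mu)\ge c_0\eps^2/16 ,
\]
so that $b_I=\Os(\eps)$ and $\bar A=\Os(\eps^2)$.

We have $\nabla\theta_j=\Os(\mu)$ and $D\theta_j=\mu^2$. By Proposition \ref{p:calculus}(ii), $\chi_jG_I=\Om(1)$, and so $a_I=\Om(\eps)$. Finally, for odd $j$ the function $s_j$ in \eqref{e:oddprofile} is slow:
\[
Ds_j=0,\qquad\nabla s_j=\mu\bigl(\nabla\xi_{j+1,2}-\nabla\xi_{j-1,2}\bigr)=\Os(1).
\]
Thus the profile of $\chi_j^2(G_I^2-1)$ is $\Os(1)$ for either parity of $j$, and $A_j^0\in\Osc_j(\eps^2)$.
\end{proof}

The class $\Osc_j(A)$ is preserved by $\partial_\vartheta^{\pm1}$ and by multiplication with $\Os(1)$ functions. Its elements are $\Om(A)$, by Proposition \ref{p:calculus}(ii). Since $\nabla\theta_{j^*}=(0,\mu)+\Os(1)$, the chain rule gives, for $f\in\Osc_j(A)$,
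\begin{equation}\label{e:rules}
\partial_1f\in\Osc_j(A),\quad
\partial_2f-\mu\,\partial_\vartheta f\in\Osc_j(A),\quad
Df-\mu^2\partial_\vartheta f\in\Osc_j(\mu A).
\end{equation}

\begin{proposition}\label{p:corrector}
\textup{(i)} If $f\in\Osc_j(A)$, then $|\langle f\rangle|\le C\eps^2A$.

\textup{(ii)} For $0\le l\le m$, the first row of $A_j^l$ belongs to $\Osc_j(\eps^2\mu^{-l})$, and $(A_j^l)_{22}\in\Osc_j(\eps^2)$. For $l<m$ we have $\Theta_j^l\in\Osc_j(\eps^2\mu^{-3})$.
\end{proposition}

\begin{proof}
(i) By \eqref{e:rules}, the function $f-\mu^{-1}\partial_2\partial_\vartheta^{-1}f$ lies in $\Osc_j(A/\mu)$, and it has the same average as $f$. Repeat this $m$ times and use $\mu^{-m}=\eps^2$.

(ii) We argue by induction on $l$; the number of steps does not depend on $\mu$. Suppose that the first row of $A_j^l$ lies in $\Osc_j(A)$, with $A=\eps^2\mu^{-l}$. Then $\Theta_j^l\in\Osc_j(A\mu^{-3})$ and $h_j^l\in\Osc_j(A\mu^{-2})$. By \eqref{e:rules}, modulo $\Osc_j(A/\mu)$ we have
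\[
\partial_2^2h_j^l\equiv-(A_j^l)_{11},\quad
\partial_2D\Theta_j^l\equiv-(A_j^l)_{12},\quad
\partial_1\partial_2h_j^l\equiv\partial_1^2h_j^l\equiv\partial_1D\Theta_j^l\equiv0 .
\]
The terms $\cB[\Theta_j^l\partial_2u]$ and $\partial_2\Theta_j^l\,Q_u$ in $\cT^2_u[\Theta_j^l]$ lie in $\Osc_j(A\mu^{-2})$. Therefore, modulo $\Osc_j(A/\mu)$,
\[
\cT^2_u[\Theta_j^l]+\cA[h_j^l]\equiv
-\begin{pmatrix}(A_j^l)_{11}&(A_j^l)_{12}\\(A_j^l)_{12}&0\end{pmatrix}.
\]
In view of \eqref{e:newton}, this proves the claim for $l+1$.
\end{proof}

\section{Estimates on $z$, $w$ and $u'$}\label{s:vel}

Proposition \ref{p:corrector} and \eqref{e:rules} give
\begin{equation}\label{e:zest}
z=\Om(\eps^2/\mu),\qquad\nabla\tilde u=\Om(1).
\end{equation}
By Proposition \ref{p:calculus}(iii), all $\Om$ bounds proved so far also hold with respect to $\tilde u$. From here to the end of Section \ref{s:stress}, the symbols $\Om$ and $\Of$ refer to $\tilde u$.

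\begin{proposition}\label{p:vel}
On $J_j$ we have $\tilde n_I-n_I=\Om(\eps^2/\mu)$. In particular $\partial_1\tilde\zeta_I$ and $\partial_2\tilde\zeta_I$ are bounded away from zero. Moreover
\begin{gather}
w=\Of(\eps),\qquad\|\partial_1\Psi_I\|_0\le C\eps/\nu,\label{e:west}\\
Z^5=\Of(\eps^2\mu/\nu),\qquad Z^6=\Of(\eps^4).\label{e:Z56}
\end{gather}
\end{proposition}

\begin{proof}
The difference $f=\tilde\zeta_I-\zeta_I$ vanishes at $t_j$ and solves
\[
D_{\tilde u}f=-z\cdot\nabla\zeta_I=\Om(\eps^2/\mu).
\]
Proposition \ref{p:calculus}(iv) with $\tau=1/\mu$ gives $f=\Om(\eps^2/\mu^2)$. This implies the first claim and the bound on $Z^6$.

For $k\in\{1,2\}$, call
\[
f=c\cos(k\nu\tilde\zeta_I)+c'\sin(k\nu\tilde\zeta_I)
\]
a \emph{wave of size $A$} if $c,c'=\Om(A)$ are supported in $\supp a_I$. Such a wave is $\Of(A)$, by Proposition \ref{p:calculus}(ii). Its spatial derivatives are waves of size $\nu A$. Since the phase is transported by $\tilde u$, the function $D_{\tilde u}f$ is a wave of size $\mu^2A$. Finally,
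\begin{equation}\label{e:second}
\partial_i\partial_{i'}f=-k^2\nu^2\,\partial_i\tilde\zeta_I\,\partial_{i'}\tilde\zeta_I\,f+\text{a wave of size }\mu\nu A .
\end{equation}

The function $\Psi_I$ is a wave of size $\eps/\nu^2$. By \eqref{e:second},
\[
\nabla^\perp\partial_1\Psi_I=\sqrt2\,a_I\,\tilde n_I\cos(\nu\tilde\zeta_I)+\Of(\eps\mu/\nu),
\]
and \eqref{e:west} follows. The $a_I$ have disjoint supports, so
\[
w\otimes w=\sum_Ia_I^2\bigl(1+\cos(2\nu\tilde\zeta_I)\bigr)\tilde n_I\otimes\tilde n_I+\Of(\eps^2\mu/\nu).
\]
On the other hand $H_I'$ is a wave of size $\eps^2/\nu^2$, and \eqref{e:second} gives
\[
\cA[H_I']=-a_I^2\cos(2\nu\tilde\zeta_I)\,\tilde n_I\otimes\tilde n_I+\Of(\eps^2\mu/\nu).
\]
Adding the last two identities, we obtain the bound on $Z^5$.
\end{proof}

\section{Estimate on the energy}\label{s:energy}

\begin{proposition}\label{p:energy}
For all times, $|E[u']-\cE|\le C\bigl(\eps\mu^2/\nu+\eps^4\bigr)$.
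\end{proposition}

\begin{proof}
Integration by parts gives
\[
E[U+\nabla^\perp\phi]=E[U]+E[\nabla^\perp\phi]-2\bigl\langle\phi\,(\partial_2U_1-\sigma^2\partial_1U_2)\bigr\rangle .
\]
We first take $U=u$ and $\phi=\partial_2\sum\Theta_j^l$. The last term is then a sum of averages of functions in $\Osc_j(\eps^2)$, so it is at most $C\eps^4$ by Proposition \ref{p:corrector}(i). Also $E[z]\le C\eps^4$ by \eqref{e:zest}. Next we take $U=\tilde u$ and $\phi=\partial_1\sum\Psi_I$. Now the last term is at most $C\eps/\nu$, by \eqref{e:zest} and \eqref{e:west}. Since $\sigma^2\langle w_2^2\rangle\le C\eps^4$, we arrive at
\[
\bigl|E[u']-E[u]-\langle w_1^2\rangle\bigr|\le C(\eps/\nu+\eps^4).
\]
By \eqref{e:split} and the definitions of $Z^5$ and $Z^6$,
\[
\langle w_1^2\rangle=\rho-\langle S_{11}\rangle+\sum_j\bigl\langle(A_j^0)_{11}\bigr\rangle+\bigl\langle Z^5_{11}+Z^6_{11}\bigr\rangle .
\]
Here $\rho-\langle S_{11}\rangle=\cE-E[u]$ by \eqref{e:rho}. The remaining terms are at most $C(\eps^4+\eps^2\mu/\nu)$, by Proposition \ref{p:corrector}(i) and \eqref{e:Z56}.
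\end{proof}

\section{Estimates on the Reynolds stress}\label{s:stress}

The off-diagonal entry of the new stress satisfies a better bound than the diagonal one. This is what allows the aspect ratio to decrease.

\begin{proposition}\label{p:stress}
We have $\pi'-\pi=\Of(\eps^2)$ and
\[
S'_{11}=\Of\bigl(\eps\mu^2/\nu+\eps^4\bigr),\qquad
S'_{12}=\Of\bigl(\eps^2\mu/\nu+\eps^4\bigr).
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} The first row of $Z^1$ vanishes, and $Z^1_{22}=\bar A_{22}=\Of(\eps^2)$. By Proposition \ref{p:corrector}(ii) and $\mu^{-m}=\eps^2$, the first row of $Z^2$ is $\Of(\eps^4)$, while $Z^2_{22}=\Of(\eps^2)$. By \eqref{e:zest}, $Z^3=\Of(\eps^4)$. The terms $Z^5$ and $Z^6$ are bounded in \eqref{e:Z56}.

\smallskip
\textbf{Step 2.} We turn to $Z^4$. The functions $D_{\tilde u}\Psi_I$ and $\Psi_I\nabla\tilde u$ are waves of size $\eps\mu^2/\nu^2$. So, by \eqref{e:T}, every entry of $\cT^1_{\tilde u}[\Psi_I]$ is a wave of size $\eps\mu^2/\nu$, with $k=1$. Hence $H_I$ is a wave of size $\eps\mu^2/\nu^3$, and
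\[
Z^4=\Of(\eps\mu^2/\nu).
\]
Moreover, \eqref{e:second} gives
\[
\partial_1\partial_2H_I=(\cT^1_{\tilde u}[\Psi_I])_{12}+\Of(\eps\mu^3/\nu^2).
\]
Thus the leading terms in the off-diagonal entry of $Z^4$ cancel. Since $\eps\nu\ge\mu^2$, we obtain $Z^4_{12}=\Of(\eps^2\mu/\nu)$.

\smallskip
\textbf{Conclusion.} Using \eqref{e:range} to compare the terms, we find
\[
Z_{11}=\Of(\eps\mu^2/\nu+\eps^4),\qquad
Z_{12}=\Of(\eps^2\mu/\nu+\eps^4),\qquad
Z_{22}=\Of(\eps^2).
\]
By \eqref{e:new}, $\pi'-\pi=-Z_{22}$, $S'_{12}=Z_{12}$ and $S'_{11}=Z_{11}-\sigma^2Z_{22}$. The claim follows because $\sigma\le\eps$.
\end{proof}

\section{Proof of Proposition \ref{p:iterate}}\label{s:proof}

Let $(v',p',R')$ be the triple whose $\Lambda$-rescaling is $(u',\pi',S')$. It solves the Euler--Reynolds system.

\smallskip
\textbf{Step 1. The increments.} Since $w=\Of(\eps)$ and $\mathbf f=(\eps\nu,\nu)$, Proposition \ref{p:calculus}(iii) shows that all $\Of$ bounds hold with respect to $u'$ as well. From now on they are understood in this sense. By \eqref{e:zest}, \eqref{e:west} and Proposition \ref{p:stress},
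\begin{equation}\label{e:final}
u'-u=\Of(\eps),\qquad\pi'-\pi=\Of(\eps^2),\qquad\nabla u'=\Of(\eps\nu).
\end{equation}
Let $r_i=\Lambda_i'/\Lambda_i$, that is,
\[
r_0=\mu N^{1-\alpha},\qquad r_1=\mu\nu,\qquad r_2=\mu N .
\]
For large $\mu$ we have
\begin{equation}\label{e:freq}
C\eps\le1,\qquad C\eps\nu\le r_0,\qquad C\nu\le r_1\le r_2 .
\end{equation}
Undoing the rescaling \eqref{e:rescale} in the first two bounds of \eqref{e:final}, we obtain \eqref{e:increments}.

\smallskip
\textbf{Step 2. Size of the errors.} From the definitions of $\eps$ and $\nu$ and from \eqref{e:K},
\begin{align}
N^{2\beta}\Bigl(\frac{\eps\mu^2}\nu+\eps^4\Bigr)
&=\eps^2\bigl(\mu^2N^{\beta+2\alpha-1}+N^{2\beta-2\alpha}\bigr)\le\frac{2\eps^2}{\mu^2},\label{e:par1}\\
N^{\alpha+\beta}\Bigl(\frac{\eps^2\mu}\nu+\eps^4\Bigr)
&=\eps^2\bigl(\mu N^{2\alpha-1}+N^{\beta-\alpha}\bigr)\le\frac{2\eps^2}{\mu^2}.\label{e:par2}
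\end{align}
The full strength of the condition $\beta+2\alpha<1$ is used in \eqref{e:par1}.

\smallskip
\textbf{Step 3. The energy.} Multiply the estimate of Proposition \ref{p:energy} by $\Lambda_0^2/\Lambda_1^2=\delta/\eps^2$ and use \eqref{e:par1}. For large $\mu$ this gives
\[
\bigl|\langle|v'|^2\rangle-e_*+\delta'/2\bigr|\le C\mu^{-2}\delta'\le\delta'/8 .
\]
Since $|e-e_*|\le\delta'/8$, the difference $e-\langle|v'|^2\rangle$ lies in $[\delta'/4,3\delta'/4]$. This proves \eqref{e:newgap}.

\smallskip
\textbf{Step 4. The new triple is adapted to $\Lambda'$.} In passing from the $\Lambda$-rescaling to the $\Lambda'$-rescaling, the operators $D_{u'}$, $\partial_1$, $\partial_2$ are divided by $r_0$, $r_1$, $r_2$. By \eqref{e:freq}, a function which is $\Of(A)$ therefore has $\|\cdot\|_{1,1}$ norm at most $CA$ in the new variables.

The entry $\partial_ku_i'$ is multiplied by $r_i/(r_kr_0)\le r_2/(r_1r_0)=1/(\mu\eps\nu)$. By \eqref{e:final}, the new velocity gradient has norm at most $C/\mu\le1$. The entries $S'_{11}$ and $S'_{12}$ are multiplied by
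\[
r_1^2/r_0^2=N^{2\beta}\qquad\text{and}\qquad r_1r_2/r_0^2=N^{\alpha+\beta}
\]
respectively. By Proposition \ref{p:stress}, \eqref{e:par1} and \eqref{e:par2}, the new stress has norm at most $C\eps^2/\mu^2\le\eps^2/\mu$. Thus \eqref{e:adapted} holds at the scale $\Lambda'$. \qed

\section{Proof of Theorem \ref{t:rigid}}\label{s:rigid}

Set $\theta_1=\beta$ and $\theta_i=\alpha$ for $i\ge2$. For $0<\ell\le1$ let $v^\ell$ be the standard spatial mollification of $v$ at scale $\ell$, and let $\tau=(v\otimes v)^\ell-v^\ell\otimes v^\ell$. Since $\tau_{ik}$ is the covariance of the increments of $v_i$ and $v_k$ with respect to the mollifier,
\[
|\tau_{ik}|\le C\ell^{\theta_i+\theta_k},\qquad|\partial_kv_i^\ell|\le C\ell^{\theta_i-1}.
\]
If $(i,k)\ne(1,1)$, it follows that $|\tau_{ik}\partial_kv_i^\ell|\le C\ell^{2\beta+\alpha-1}$. The same bound holds for $i=k=1$, because
\[
|\partial_1v_1^\ell|=\Bigl|\sum_{k\ge2}\partial_kv_k^\ell\Bigr|\le C\ell^{\alpha-1}.
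\]
Mollifying \eqref{e:euler} and testing with $v^\ell$, we get
\[
\frac d{dt}\int|v^\ell|^2dx=2\sum_{i,k}\int\tau_{ik}\,\partial_kv_i^\ell\,dx .
\]
Furthermore $e-\int|v^\ell|^2dx=\int\operatorname{tr}\tau\,dx$, which is at most $C\ell^{2\beta}$ in absolute value. Hence
\[
|e(t)-e(s)|\le C\bigl(\ell^{2\beta}+|t-s|\,\ell^{2\beta+\alpha-1}\bigr).
\]
The choice $\ell=|t-s|^{1/(1-\alpha)}$ gives the stated estimate. If $2\beta+\alpha>1$, its exponent exceeds $1$, and so $e$ is constant. \qed

\end{document}
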